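\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\D{\mathcal D}\def\E{\mathcal E}\def\G{\mathcal G}
\def\pa{\partial}\def\eps{\varepsilon}\def\wt{\widetilde}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\erf}{erf}\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\fl}{fl}

\begin{document}
\title[Edge corrections for planar symplectic ensembles]{Optimal convergence rates and oscillating edge corrections for planar symplectic ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar symplectic ensembles with a general potential near a regular point of the real axis. At the real edge, the subleading term of the kernel is determined by local data up to a single shift, whatever the droplet looks like elsewhere. The shift is $O(\log N)$, and this order is attained. For droplets with analytic boundary and any number of components we compute the shift. It is the mean of a linear form in a discrete Gaussian vector, and it is quasi-periodic in $N$. In the real bulk we find the exact rate of convergence. The proofs rest on an approximate Christoffel--Darboux identity and on an explicit kernel on a Schottky double.
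\end{abstract}
\maketitle

\section{Introduction and main results}

How much do the eigenvalues at one edge of the spectrum know about the rest of it? We ask this for the planar symplectic ensemble
\begin{equation}\label{Gibbs}
d\mathbf P_N=\frac1{Z_N}\prod_{j>k}|\zeta_j-\zeta_k|^2|\zeta_j-\bar\zeta_k|^2\prod_{j=1}^N|\zeta_j-\bar\zeta_j|^2e^{-NQ(\zeta_j)}\,dA(\zeta_j),\qquad dA=\frac{d^2\zeta}{\pi},
\end{equation}
which for $Q=|\zeta|^2$ goes back to Ginibre \cite{Gi}.

Its scaling limits on the real axis have been found for many exactly solvable potentials; see \cite{Ka,ABK,BES}, the survey \cite{BF}, and the recent work \cite{AAL} on products. The closest predecessor of this paper is the work of Byun and Ebke \cite{BE} on the elliptic potential $(|\zeta|^2-\tau\re\zeta^2)/(1-\tau^2)$. They proved exponential convergence in the real bulk, and computed the $N^{-1/2}$ term at the real edge with an error $O(N^{-1+\eps})$.

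For the determinantal counterpart of \eqref{Gibbs}, edge universality is due to Hedenmalm and Wennman \cite{HW}, and to Cronvall and Wennman \cite{CW} for droplets with several components. The first correction to the edge density was found by Lee and Riser \cite{LR} for the ellipse and by Ameur \cite{Am} for connected droplets. For radial potentials with a spectral gap, Ameur, Charlier and Cronvall \cite{ACC} discovered that this correction oscillates. Our aim is to treat \eqref{Gibbs} with neither connectedness nor rotational symmetry.

\medskip
We now describe the setting. The potential $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous and finite on some open set, with $Q(\bar\zeta)=Q(\zeta)$ and $\liminf_{\zeta\to\infty}Q/\log|\zeta|>4$. Let $\sigma$ be the probability measure minimising $\iint\log\frac1{|\zeta-\eta|}\,d\sigma\,d\sigma+\frac12\int Q\,d\sigma$. Its support $S$ is the droplet, and we assume that $Q$ is Lipschitz near $S$. For a suitable constant,
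\[
\check Q(\zeta):=4\int\log|\zeta-\eta|\,d\sigma(\eta)+\mathrm{const}
\]
equals $Q$ on $S$, is at most $Q$ almost everywhere, and is bounded below \cite{ST}. By \cite{Ka}, the correlation functions are
\begin{equation}\label{Pf}
\mathbf R_{N,k}=\prod_{j=1}^k(\bar\zeta_j-\zeta_j)e^{-NQ(\zeta_j)}\,
\Pf\begin{bmatrix}\varkappa_N(\zeta_j,\zeta_l)&\varkappa_N(\zeta_j,\bar\zeta_l)\\ \varkappa_N(\bar\zeta_j,\zeta_l)&\varkappa_N(\bar\zeta_j,\bar\zeta_l)\end{bmatrix}_{j,l=1}^k,
\end{equation}
where $\varkappa_N$ is the pre-kernel recalled in Subsection~\ref{S21}.

Suppose that $Q$ is $C^\infty$ near $p\in\R$ and that $\Delta Q(p)>0$, where $\Delta=\pa\bar\pa$. We call $p$ a \emph{bulk point} if it is interior to $S$. We call it an \emph{edge point} if, near $p$, the set $S$ is the closed region on one side of a $C^\infty$ arc through $p$. After a reflection, $S$ is then given locally by $x\le p-\frac12\mathsf ky^2+\cdots$, where $\mathsf k$ is the curvature. Put
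\[
\delta=\tfrac12\Delta Q(p),\qquad h=(N\delta)^{-1/2},\qquad \ell=\pa_x\log\Delta Q(p).
\]
Fix $H$, holomorphic near $p$ and real on $\R$, such that
\[
Q-2\re H=2\delta|\zeta-p|^2\big(1+\tfrac\ell2\re(\zeta-p)\big)+O(|\zeta-p|^4).
\]
If $\Delta Q$ is constant near $p$, choose $H$ so that the error vanishes. The rescaled correlation functions $R_{N,k}(z_1,\dots,z_k)=h^{2k}\mathbf R_{N,k}(p+hz_1,\dots,p+hz_k)$ are given by \eqref{Pf} with $NQ$ and $\varkappa_N$ replaced by
\begin{align*}
Q_N(z)&=N(Q-2\re H)(p+hz)=2|z|^2+O(h),\\
\wt\kappa_N(z,w)&=h^3e^{-NH(p+hz)-NH(p+hw)}\varkappa_N(p+hz,p+hw).
\end{align*}

Our first result extends the differential equation of \cite[Proposition 1.1]{BE} to general $Q$. It is best stated in adapted coordinates. Let $\psi,G$ be holomorphic near $0$ and real on $\R$, with $\psi(0)=p$ and $\psi'(0)=1$. Set
\begin{equation}\label{hat}
\hat f(z)=\big(h\psi'(hz)\big)^{3/2}e^{-NG(hz)}f(\psi(hz)),
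\end{equation}
and let $k_N$ be the transform of $\varkappa_N$ in both variables. Write $\E(s)=e^{s^2}\erfc(s)$.

\begin{prop}\label{CD}
Let $K>0$. In each case below there is an operator $\D=\sum_{j<M}h^jD_j$ with the stated property. Here $D_0=\pa_z-4z$, and the $D_j$ are differential operators with polynomial coefficients, independent of $N$.
\begin{itemize}
\item At a bulk point, for any $\psi$ and for $G(u)=H(\psi(u))-\delta u^2$, we have locally uniformly
\begin{equation}\label{CDb}
\D_zk_N(z,w)=2e^{(z+w)^2}+O(N^{-K}).
\end{equation}
\item At an edge point, fix $0<\gamma\le\frac1{16}$ and put $\rho=N^{-2\gamma}$, $L=\rho/h$. For suitable $\psi$ and $G$,
\begin{equation}\label{CDe}
\D_z\D_wk_N(z,w)=\tfrac12(\D_w-\D_z)\E(z+w)+\sum c_{ab}z^aw^b+O(N^{-K}).
\end{equation}
The polynomial is real and of bounded degree, with $c_{ab}=-c_{ba}=O(L^{-a-b}\rho\log N)$. For each fixed $R$, the error is uniform for $z,w$ in $\Sigma=\{-R\le\re z\le5L,\ |\im z|\le R\}$.
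\end{itemize}
\end{prop}

To state the main theorem, let $\mathcal L=z^2\pa_z+w^2\pa_w+3(z+w)$ and
\begin{align*}
\kappa_{\rm bulk}&=\sqrt\pi\,e^{z^2+w^2}\erf(z-w),\\
\kappa_{\rm edge}&=\frac{e^{z^2+w^2}}{\sqrt2}\int_0^\infty\Big[e^{-2(z+t)^2}\erfc(\sqrt2(w+t))-(z\leftrightarrow w)\Big]dt,\\
\kappa_{\rm shift}&=\frac{e^{z^2+w^2}}{\sqrt2}\Big[e^{-2z^2}\erfc(\sqrt2w)-(z\leftrightarrow w)\Big],\\
\kappa_{\rm curv}&=\frac{e^{z^2+w^2}}{6\sqrt2}\Big[\Big(z^2e^{-2z^2}\erfc(\sqrt2w)+\sqrt{\tfrac2\pi}\,we^{-2z^2-2w^2}\Big)-(z\leftrightarrow w)\Big].
\end{align*}
The first two are the Ginibre limits \cite{Ka,ABK}. The third is the derivative of $\kappa_{\rm edge}$ with respect to the position of the edge.

\begin{thm}\label{main}
The following hold as $N\to\infty$, locally uniformly in $z,w$.
\begin{itemize}
\item \textbf{\textup{(The real bulk)}} At a bulk point, $\wt\kappa_N$ has a complete expansion in powers of $h$, beginning with
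\[
\wt\kappa_N=\kappa_{\rm bulk}+h\,\tfrac\ell4\,\mathcal L\kappa_{\rm bulk}+O(h^2).
\]
If $\Delta Q-\Delta Q(p)$ vanishes at $p$ to exact order $m$, then $R_{N,1}$ converges at the exact rate $N^{-m/2}$. If $\Delta Q$ is constant near $p$, then $\wt\kappa_N=\kappa_{\rm bulk}+O(e^{-cN})$ for some $c>0$.
\item \textbf{\textup{(The real edge)}} At an edge point there are real numbers $s_N=O(\log N)$ such that, for every $\eps>0$,
\begin{equation}\label{edge}
\wt\kappa_N=\kappa_{\rm edge}+h\Big[\tfrac\ell4\,\mathcal L\kappa_{\rm edge}+\big(\mathsf k+\tfrac\ell2\big)\kappa_{\rm curv}+s_N\,\kappa_{\rm shift}\Big]+O(N^{-1+\eps}).
\end{equation}
There is a $C^\infty$ potential for which $-s_N\asymp\log N$. Thus $N^{-1/2}\log N$ is the optimal general rate.
\item \textbf{\textup{(Outside the droplet)}} If $Q(p)>\check Q(p)$, then $\mathbf R_{N,k}=O(e^{-cN})$ near $(p,\dots,p)$.
\end{itemize}
\end{thm}

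All non-local information in \eqref{edge} is carried by $s_N$, which we now identify. Let $U$ be the component of $\hat\C\setminus S$ adjacent to the edge point $p$. We call $U$ \emph{regular} if:
\begin{itemize}
\item $\pa U$ consists of disjoint real-analytic Jordan curves $\Gamma_0\ni p,\Gamma_1,\dots,\Gamma_\nu$, and $U\cup S$ is a neighbourhood of $\overline U$;
\item $Q$ is real-analytic with $\Delta Q>0$ near $\pa U$, and $Q>\check Q$ in $U$.
\end{itemize}
Let $\Omega_j$ be the component of $\hat\C\setminus U$ bounded by $\Gamma_j$, and let $\Gamma_{\bar\jmath}$ be the mirror image of $\Gamma_j$. For $V$ harmonic in $U$, let $2\pi\fl_j(V)$ be the flux of $\nabla V$, away from $\Omega_j$, through a curve in $U$ parallel to $\Gamma_j$. Let $\mathcal H$ be the Poisson integral in $U$ of $\log(|\im\zeta|/\sqrt{\Delta Q})$, and define $\mathsf b$ by
\[
\mathcal H(p+x)=\log x+\mathrm{const}+\mathsf bx+O(x^2),\qquad x\downarrow0 .
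\]
The numbers of the points $\zeta_i,\bar\zeta_i$ near the sets $\Omega_j$ are modelled by
\[
\mathcal N=\Big\{n\in\Z^{\nu+1}:\ \sum n_j=2N,\quad n_j=n_{\bar\jmath},\quad n_j\text{ even if }j=\bar\jmath\Big\}.
\]
For $n\in\mathcal N$, let $V_n$ be the harmonic function in $U$ that is constant on each $\Gamma_j$, vanishes on $\Gamma_0$, and satisfies
\[
\fl_j(V_n)=n_j-2N\sigma(\Omega_j)+\tfrac12\fl_j(\mathcal H).
\]
Let $\mathsf p_n$ be the probability distribution on $\mathcal N$ proportional to $\exp\big(-\frac1{4\pi}\int_U|\nabla V_n|^2\,d^2\zeta\big)$.

\begin{thm}\label{theta}
If $U$ is regular, then \eqref{edge} holds with
\begin{equation}\label{sN}
s_N=\frac14\sum_{n\in\mathcal N}\mathsf p_n\,\pa_xV_n(p)-\frac{\mathsf b}8-\frac{5\mathsf k+7\ell}{48}.
\end{equation}
\end{thm}

\begin{rmk*}
If $\nu=0$, the sum vanishes. For the elliptic potential we have $\ell=0$, $h\mathsf k=N^{-1/2}(\frac{1+\tau}{1-\tau})^{3/2}$ and $\mathsf b=-\mathsf k(\frac12+\frac{1-\tau}{1+\tau})$. Hence $s_N=\frac{\mathsf k}{12}\frac{1-2\tau}{1+\tau}$, and we recover \cite[Theorem 1.2]{BE}.

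If $\nu\ge1$, the sum is a logarithmic derivative of the theta function that normalises $\mathsf p_n$. The direction of differentiation is non-zero by Hopf's lemma, and no Fourier coefficient of this theta function vanishes. The sum is therefore a non-constant periodic function of the numbers $2N\sigma(\Omega_j)$. In particular, $s_N$ has no limit when $1$ and the masses $\sigma(\Omega_j)$, $j\ge1$, one from each mirror pair, are rationally independent. Non-real points and singular boundary points are not treated here.
\end{rmk*}

\begin{rmk*}
Several ideas are borrowed. Differential equations for pre-kernels come from \cite{Ka,ABK,BE}. The use of Bernstein--Walsh bounds and $\bar\pa$-corrected test functions follows \cite{AKM,HW,CW}. Pairing a polynomial with its planar Cauchy transform follows \cite{IT,He}. Sums over filling numbers appear in \cite{BDE,ACC}. The kernel \eqref{model} is modelled on the Szeg\H{o} kernels of \cite{Fa} and on the Prym theta formulas of \cite{DJKM}.
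\end{rmk*}

\subsection*{Organisation of the paper}
Section~\ref{S2} contains a priori bounds for $\varkappa_N$ and the proof of Proposition~\ref{CD}. Both theorems are proved in Section~\ref{S3}. Two estimates are deferred to Appendix~\ref{App}.

\section{Generalised Christoffel--Darboux identity}\label{S2}

An exponent written $C$ never depends on $N$, $\gamma$, or the auxiliary parameters $d,M$. We call $f$ \emph{real} if $f(\bar\zeta)=\overline{f(\zeta)}$, and we put $\mu=e^{N\check Q/2}$ and $x_-=\max(-x,0)$.

\subsection{The skew-symmetric form}\label{S21}
Let $\mathcal P$ be the space of polynomials of degree less than $2N$, and let
\[
\langle g,f\rangle_s=2\int g(\zeta)f(\bar\zeta)(\zeta-\bar\zeta)e^{-NQ}\,dA .
\]
For real $f,g$ this equals $4\int\im\zeta\,\im(f\bar g)e^{-NQ}dA$. The skew-orthogonal expansion in \cite{Ka} says that $\varkappa_N$ is the real antisymmetric element of $\mathcal P\otimes\mathcal P$ with
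\[
\langle g,\varkappa_N(\cdot,\eta)\rangle_s=g(\eta),\qquad g\in\mathcal P.
\]
The form is indefinite, but its inverse is controlled by the norms
\[
\|f\|_Y^2=\int\frac{Y(\im\zeta)^2}{Y^2+|\zeta-p|^2}|f|^2e^{-NQ}dA,\qquad 0<Y\le1 .
\]

\begin{lem}\label{apriori}
\textup{(a)} For every linear functional $\lambda$ on $\mathcal P$, $\|(\mathrm{id}\otimes\lambda)\varkappa_N\|_Y\le\|\lambda\|_Y^*$.

\textup{(b)} For $f\in\mathcal P$ we have $|f|\le CN^2\|f\|_1\mu$. Hence $|\varkappa_N(\zeta,\eta)|\le CN^4\mu(\zeta)\mu(\eta)$.

\textup{(c)} For $\zeta,\eta\in\R$, $\varkappa_N(\zeta,\eta)$ has the sign of $\zeta-\eta$.
\end{lem}

\begin{proof}
(a) First let $\lambda$ be real on real polynomials, so that $q=(\mathrm{id}\otimes\lambda)\varkappa_N$ is real. Put $Z=(\zeta-p)/Y$. Since $2N-1$ is odd, we can write $q=(aZ+b)f$ with $a,b,f$ real, $a^2+b^2=1$ and $\deg f\le2N-2$. Let $g=(a-bZ)f$. Then $\im(q\bar g)=|f|^2\im Z$ and $|q|^2+|g|^2=(1+|Z|^2)|f|^2$. Therefore
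\[
\lambda(g)=\langle g,q\rangle_s=4\big(\|q\|_Y^2+\|g\|_Y^2\big)\ge8\|q\|_Y\|g\|_Y .
\]
For general $\lambda$, split it into real and imaginary parts.

(b) Let $\zeta_0\in S$. The mean of $\log|\im\zeta|$ over the disc $|\zeta-\zeta_0|<1/N$ is at least $-\log N-C$. Subharmonicity of $\log|f|$ and Jensen's inequality give the bound at $\zeta_0$. It extends to $\C$ by the Bernstein--Walsh inequality $\sup_\C|f|/\mu=\sup_S|f|/\mu$ \cite[Theorem III.2.1]{ST}.

(c) Let $x$ be a real zero of $q=\varkappa_N(\cdot,\eta)$ and put $f=q/(\zeta-x)$. Then $f(\eta)=\langle f,q\rangle_s=4\int(\im\zeta)^2|f|^2e^{-NQ}dA>0$. Since $q(\eta)=0$, this forces $x=\eta$ and $q'(\eta)>0$.
\end{proof}

\begin{lem}\label{dbar}
Let $g$ be smooth and $O(|\zeta|^{2N-1})$ at infinity. Suppose that $\bar\pa g$ is supported in a fixed compact set and that $|\bar\pa g|\le\epsilon\mu$. Then there is $g_*\in\mathcal P$ with
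\[
\int|g-g_*|^2(1+|\zeta|^2)e^{-NQ}dA\le C\epsilon^2,\qquad |g-g_*|\le CN\epsilon\mu\quad\text{near }p .
\]
Consequently $\langle g,\varkappa_N(\cdot,\eta)\rangle_s=g(\eta)+O(N^2\epsilon\mu(\eta))$ for $\eta$ near $p$.
\end{lem}

\begin{proof}
The weight $\varphi=(N-\frac12)\check Q$ is subharmonic. By \cite[Theorem 4.4.2]{Ho} there is $v$ with $\bar\pa v=\bar\pa g$ and
\[
\int|v|^2e^{-\varphi}(1+|\zeta|^2)^{-2}dA\le\int|\bar\pa g|^2e^{-\varphi}dA\le C\epsilon^2 .
\]
Since $\check Q=4\log|\zeta|+O(1)$ at infinity, the entire function $g_*=g-v$ lies in $\mathcal P$. For large $N$ we have $(1+|\zeta|^2)^3e^{-NQ}\le Ce^{-\varphi}$ a.e., which gives the first bound. The second follows from the Cauchy--Pompeiu formula on discs of radius $1/N$, because $\check Q$ is $C^{1,1}$ near $p$ \cite{HM}. For the last claim use the Cauchy--Schwarz inequality and Lemma~\ref{apriori}.
\end{proof}

\subsection{Local coordinates}
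Write $u=t+i\theta$ and $\xi=x+iy$, and put
\[
W=Q\circ\psi-2\re G,\qquad \check W=\check Q\circ\psi-2\re G,\qquad J=\frac{\im\psi}{\theta}\,\frac{\operatorname{Jac}\psi}{|\psi'|^3}.
\]
Then $J=1+O(|u|^2)$, and for $g$ supported near $p$,
\begin{equation}\label{local}
\langle g,f\rangle_s=\int\hat f(\xi)\hat g(\bar\xi)\,\omega_N(\xi)\,dA(\xi),\qquad \omega_N(\xi)=2(\bar\xi-\xi)J(h\xi)e^{-NW(h\xi)} .
\end{equation}
At a bulk point, $W=\check W=4\delta t^2+O(|u|^3)$.

At an edge point, take a real conformal map $\psi$ of a right half-disc onto the outer side of the arc near $p$, sending the diameter into the arc. Take $G$ real and holomorphic there with $2\re G=\check Q\circ\psi$. Both are smooth up to the diameter, and we extend them to real smooth functions near $0$, with $\psi':=\pa\psi$. Then $\bar\pa\psi$ and $\bar\pa G$ vanish to infinite order on $t=0$. Since $\check Q\in C^{1,1}$, the function $W$ vanishes there together with its gradient. It is even in $\theta$, so
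\begin{equation}\label{W}
W=4\delta t^2\big(1+O(|t|+\theta^2)\big),\qquad \check W=W\,\mathbf 1_{t<0}.
\end{equation}
In Proposition~\ref{CD} we use the Taylor polynomials of degree $M+1$ of $\psi$ and $G$, or the functions themselves if they extend holomorphically. For $|u|=O(N^{-\gamma})$, this truncation changes $NW$ and $N\check W$ by $O(N^{1-\gamma M})$.

Expand formally $\omega_N=e^{-4x^2}\sum_jh^jP_j$. Each $P_j$ is a polynomial, odd in $y$. It is a linear combination of the polynomials
\[
P_{a,b}=\xi^ae^{4x^2}(-\pa_\xi)^be^{-4x^2}.
\]
We define $D_j$ by replacing $P_{a,b}$ with the operator $f\mapsto\pa_z^b(z^af)$. Since $P_0=4x-4\xi$, this gives $D_0=\pa_z-4z$. At an edge point, every Taylor term of $W$ is divisible by $t^2$, so
\begin{equation}\label{degree}
\text{only indices $a\le j+1$ occur in $P_j$, and only $a\le1$ occur in $P_1$.}
\end{equation}
For the second claim, note that the cubic term of $W$ is even in $\theta$, hence a multiple of $t^3$.

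\subsection{Derivation of a differential equation}
We have $\E(s)=\frac2{\sqrt\pi}\int_0^\infty e^{-\lambda^2-2\lambda s}d\lambda$ and $\E(s)+\E(-s)=2e^{s^2}$. Hence
\begin{equation}\label{Ebound}
|\E^{(d)}(s)|\le C_d(1+|s|)^{-d-1}+C_d(1+|s|)^d|e^{s^2}|\,\mathbf 1_{\re s<0}.
\end{equation}
Let $\mathcal B=\{|x|,|y|\le X\}$ with $X$ large. The next two lemmas are proved in Appendix~\ref{App}.

\begin{lem}\label{gauss}
Let $f$ be holomorphic in $|\xi|\le5X$.

\textup{(a)} If $|f|\le e^{9x^2/4}$ and $|z|\le X/10$, then
\[
2\int_{\mathcal B}P_{a,b}\,f\,e^{(z+\bar\xi)^2-4x^2}dA=\pa_z^b(z^af)+O(e^{-X^2/4}).
\]

\textup{(b)} If $|f|\le e^{9x_-^2/4}$ and $|z|\le X/20$, then
\[
\int_{\mathcal B}P_{a,b}\,f\,\E^{(d)}(z+\bar\xi)e^{-4x^2}dA=\pa_z^{b+d}(z^af)+O(X^{a-d}).
\]
\end{lem}

\begin{lem}\label{meso}
At an edge point, for $M$ large and $|z-3L|,|w-3L|\le2L$,
\[
zw\,k_N(z,w)=\frac1{8\sqrt\pi}\,\frac{z-w}{z+w}+O(\rho\log N).
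\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{CD}]
Let $\chi$ be a cutoff function, equal to $1$ on $\mathcal B$ and supported in $2\mathcal B$.

In the bulk take $X=N^{1/8}$ and $\hat g(\xi)=2\chi e^{(z+\xi)^2}$. Lemma~\ref{dbar} applies with $\epsilon=N^Ce^{-X^2/2}$, and $|k_N(\xi,w)|\le N^Ce^{2x^2}$ by Lemma~\ref{apriori}. On $2\mathcal B$, truncating $\omega_N$ after $M$ terms causes an error $O(XN^{-M/8}e^{-4x^2})$. For large $M$, \eqref{CDb} now follows from \eqref{local} and Lemma~\ref{gauss}(a).

At the edge take $X=N^{-\gamma}/h$ and $\hat g(\xi)=\chi\,\E^{(d)}(z+\xi)$. For $z,w\in\Sigma$ and $|\xi|\le5X$, Lemma~\ref{apriori}, \eqref{W} and \eqref{Ebound} give
\[
|k_N(\xi,w)|\le N^Ce^{9x_-^2/4},\qquad |\hat g(\xi)|\le C_d(1+|z+\xi|)^{-d-1}e^{5x_-^2/4}.
\]
So Lemma~\ref{dbar} yields
\[
\int_{\mathcal B}k_N(\xi,w)\E^{(d)}(z+\bar\xi)\,\omega_N\,dA=\E^{(d)}(z+w)+O(N^CX^{-d}).
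\]
The region $|x|>\log N$ contributes less than any power of $N$, both for $\omega_N$ and for its truncation. On the rest of $\mathcal B$ the two weights differ by $O(N^{C-\gamma M/2}e^{-4x^2})$. By \eqref{degree}, the factors $h^jX^a$ arising in Lemma~\ref{gauss}(b) are at most $X$. Choosing $M$ large in terms of $d$ and $\gamma$, we obtain
\[
\pa_z^d\big[\D_zk_N-\E(z+w)\big]=O(N^CX^{-d}).
\]
By Taylor's formula, the bracket is a polynomial in $z$ of degree less than $d$, up to an error $O(N^C(L/X)^d)=O(N^{C-\gamma d})$.

Now consider the antisymmetric function
\begin{align*}
F_N&:=\D_z\D_wk_N-\tfrac12(\D_w-\D_z)\E(z+w)\\
&\phantom{:}=\D_w\big[\D_zk_N-\E(z+w)\big]+\tfrac12(\D_z+\D_w)\E(z+w).
\end{align*}
Letting $X\to\infty$ in Lemma~\ref{gauss}(a), and using that $P_j$ is odd in $y$, we find $(\D_z+\D_w)e^{(z+w)^2}=0$. Since $\E'=2s\E-2/\sqrt\pi$, the last term of $F_N$ is therefore a polynomial. The coefficients of $\D_w$ are $O(L)$ on $\Sigma$, and $R$ is arbitrary, so Cauchy's estimates apply to the error. Thus, for $d$ large, $F_N$ is a polynomial in $z$ of bounded degree, up to $O(N^{-K})$. By antisymmetry the same holds in $w$. Hence $F_N$ agrees on $\Sigma^2$, up to $O(N^{-K})$, with its Lagrange interpolant $\sum c_{ab}z^aw^b$ on a uniform grid of bounded size in $[2L,4L]^2$.

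It remains to bound $F_N$ on this square. By \eqref{degree}, there is a polynomial $\mathsf a(u)=1+O(u^2)$ such that
\[
\D f(z)=-4z\,\mathsf a(hz)f(z)+O\big(\sup\nolimits_{|\xi-z|\le L}|f(\xi)|\big),\qquad z\in[2L,4L].
\]
Lemma~\ref{meso} gives $k_N=O(L^{-2})$ on these discs. So, with $u=hz$ and $v=hw$,
\begin{equation}\label{FN}
F_N=16zw\,\mathsf a(u)\mathsf a(v)\,k_N-\frac2{\sqrt\pi}\,\frac{u\,\mathsf a(u)-v\,\mathsf a(v)}{u+v}+O(1/L).
\end{equation}
By Lemma~\ref{meso} again this is $O(\rho\log N)$, and the bound on $c_{ab}$ follows.
\end{proof}

\section{Asymptotic analysis for the correlation kernels}\label{S3}

With $Z(z)=\psi^{-1}(p+hz)/h$, the two rescaled kernels are related by
\begin{equation}\label{transfer}
\wt\kappa_N(z,w)=\mathsf c(z)\mathsf c(w)\,k_N(Z(z),Z(w)),\qquad \mathsf c=(Z')^{3/2}e^{N(G-H\circ\psi)(hZ)} .
\end{equation}

\subsection{Inside the bulk}\label{S31}
Let $\mathcal If=\int_w^ze^{2z^2-2s^2}f(s,w)\,ds$ and $k_0=\mathcal I(2e^{(z+w)^2})=e^{z^2+w^2}\kappa_{\rm bulk}$. Since $k_N(w,w)=0$, equation \eqref{CDb} reads
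\[
k_N=k_0-\mathcal I(\D-D_0)k_N+O(N^{-K}).
\]
We start from $k_N=O(N^C)$ and iterate, using Cauchy's estimates. This gives the complete expansion. For $\psi=p+u-\ell u^2/4$ the cubic term of $W$ vanishes, so $D_1=0$ and $k_N=k_0+O(h^2)$. Here $Z=z+h\ell z^2/4+O(h^2)$, and \eqref{transfer} gives the stated first correction.

Now take $\psi=p+u$. If $\Delta Q$ is constant near $p$, then $\omega_N=P_0e^{-4x^2}$ exactly. The proof of \eqref{CDb} then works with $X=c/h$, $\D=D_0$ and an exponentially small error.

Suppose instead that the order of vanishing is $m$. As $R_{N,1}$ does not depend on $H$, we may assume that $Q_N=2|z|^2+h^mV(z,\bar z)+O(h^{m+1})$, where $V$ is a polynomial with $\pa_z\pa_wV\not\equiv0$. Then $k_N=k_0+h^mk_m+O(h^{m+1})$ with $D_0k_m=-D_mk_0$. If the $h^m$ term of $R_{N,1}$ vanished identically, we would have $k_m=Vk_0$. Since $\pa_zk_0=4zk_0+2e^{(z+w)^2}$, this would give
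\[
\big(\pa_zV(z,w)+p_1(z)\big)k_0+p_2(z,w)e^{(z+w)^2}=0
\]
with polynomials $p_1,p_2$. But $e^{s^2}\erf s$ is not rational, so $\pa_zV=-p_1(z)$, a contradiction.

\subsection{At the edge}\label{S32}
Put $\mathsf g=\mathsf k+\ell/2$. Here $\psi=p+u+\frac12\mathsf ku^2+\cdots$, so
\[
N(Q-2\re H)(\psi(h\xi))=2|\xi|^2+2h\mathsf g\,x|\xi|^2+O(h^2).
\]
The function $NW(h\xi)$ differs from this by a harmonic function, and its Taylor terms are divisible by $x^2$. It follows that
\begin{equation}\label{cubic}
NW(h\xi)=4x^2+\tfrac83h\mathsf gx^3+O(h^2),\qquad N(G-H\circ\psi)(h\xi)=-\xi^2-\tfrac13h\mathsf g\xi^3+O(h^2).
\end{equation}
Thus $P_1=-\frac83\mathsf gx^3(4x-4\xi)$. With $T=\frac{\mathsf g}{48}(\pa^3+6\pa)$, this gives
\begin{equation}\label{D1}
D_1=\tfrac{\mathsf g}6(\pa^3+6\pa)\circ z-\tfrac{\mathsf g}{24}(\pa^4+12\pa^2+12)=-(TD_0+D_0T).
\end{equation}

Let $I=e^{-z^2-w^2}\kappa_{\rm edge}$. Integration by parts gives
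\begin{equation}\label{dI}
\pa_zI=e^{-(z-w)^2}\erfc(z+w)-\tfrac1{\sqrt2}e^{-2z^2}\erfc(\sqrt2w).
\end{equation}
The functions $k_0=e^{z^2+w^2}\kappa_{\rm edge}$ and $k_{\rm s}=e^{z^2+w^2}\kappa_{\rm shift}$ are bounded for $\re z,\re w\ge-R$. They satisfy
\[
D_{0,z}D_{0,w}k_0=\tfrac12(D_{0,w}-D_{0,z})\E(z+w),\qquad D_{0,z}D_{0,w}k_{\rm s}=\tfrac8{\sqrt\pi}(z-w).
\]
Write $c_{10}=\frac8{\sqrt\pi}ht_N$, so that $t_N=O(\log N)$, and set
\[
\mathsf e_N=k_N-k_0-h\big[(T_z+T_w)k_0+t_Nk_{\rm s}\big].
\]
Insert this in \eqref{CDe}. By \eqref{D1} and the identity $T_z\E(z+w)=T_w\E(z+w)$, the terms of order $1$ and $h$ cancel. Hence $\D_z\D_w\mathsf e_N=O(N^{-1+3\gamma})$ on half-strips of length $O(\log N)$.

On such half-strips, the bounds $f=O(N^C)$ and $\D f=O(N^{-1+3\gamma})$ imply $f=O(N^{-1+3\gamma})$. Indeed,
\[
f(z)=e^{2z^2-2(z+\log N)^2}f(z+\log N)-\int_0^{\log N}e^{-4zs-2s^2}D_0f(z+s)\,ds,
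\]
and $\D-D_0$ has coefficients $O(h\log^2N)$. Each use of this formula therefore improves the bound on $f$ by a factor $N^{-1/3}$ on a smaller half-strip, until the claimed bound is reached. Applying this in $z$ and then in $w$, we get $\mathsf e_N=O(N^{-1+3\gamma})$.

We substitute into \eqref{transfer}, using \eqref{cubic} and $Z=z-\frac12h\mathsf kz^2+O(h^2)$. The coefficient of $h$ in $\wt\kappa_N$ becomes
\[
\tfrac\ell4\mathcal L\kappa_{\rm edge}+t_N\kappa_{\rm shift}+\tfrac{\mathsf g}{48}e^{z^2+w^2}\Big[(\pa_z^2+12z\pa_z+24z^2+18)\pa_zI-(z\leftrightarrow w)\Big].
\]
By \eqref{dI}, the first term in the bracket is a symmetric function of $z,w$ plus
\[
\tfrac1{\sqrt2}(8z^2-14)e^{-2z^2}\erfc(\sqrt2w)-\tfrac2{\sqrt\pi}(6z+2w)e^{-2z^2-2w^2}.
\]
Since $\gamma$ is arbitrarily small, this proves \eqref{edge} with
\begin{equation}\label{st}
s_N=t_N-\tfrac7{24}\mathsf g=O(\log N).
\end{equation}
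To make $s_N$ independent of $\eps$, adjust it so that the remainder in \eqref{edge} vanishes at a fixed real pair $(z,w)$ where $\kappa_{\rm shift}\neq0$.

\subsection{Outside the bulk}\label{S33}
The last assertion of Theorem~\ref{main} follows from Lemma~\ref{apriori}(b), because $Q-\check Q$ is lower semicontinuous. In the rest of this subsection $U$ is regular, and we find the leading term of $\varkappa_N$ in $U$.

Orient $\pa U$ with $U$ on its right. Complex conjugation on $\pa U$ extends to a holomorphic involution $\iota$ of a neighbourhood of $\pa U$, which exchanges the two sides. If $j=\bar\jmath$, then $\Gamma_j$ has exactly two real points $x_j^\pm$, labelled so that $x_j^\pm\pm t\in U$ for small $t>0$. The other curves do not meet $\R$. The one-form
\[
\varpi=\sqrt{\frac{32\pi}{N\Delta Q}}\;\im\zeta\;e^{-NQ}\,|d\zeta|
\]
extends holomorphically from $\pa U$. It satisfies $\iota^*\varpi=\varpi$, and its only zeros are simple ones at the $x_j^\pm$.

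We call $(f,\tilde f)$ a \emph{pair} if $\tilde f$ is holomorphic near $\pa U$ and $\tilde f\,d\zeta=(f\circ\iota)\,\varpi$. Then $f$ has at most simple poles at the points $x=x_j^\pm$, and we put
\[
r_f(x)=\mu(x)^{-1}\Delta Q(x)^{-1/4}\lim_{U\cap\R\ni\zeta\to x}|\zeta-x|f(\zeta).
\]
For two pairs, the form $\alpha=(\tilde f_1f_2+f_1\tilde f_2)\,d\zeta$ is $\iota$-invariant. Let $\Gamma_j'\subset U$ be a mirror-symmetric family of curves parallel and close to the $\Gamma_j$. The involution carries $\Gamma'_j$ to the other side of $\Gamma_{\bar\jmath}$ and reverses its orientation. So the residue theorem gives
\begin{equation}\label{period}
\frac1{2\pi i}\oint_{\Gamma'_j}\alpha=\sqrt{\frac{32\pi}N}\,\Big[r_{f_1}r_{f_2}\Big]_{x_j^-}^{x_j^+}\quad(j=\bar\jmath),\qquad \oint_{\Gamma'_j\cup\Gamma'_{\bar\jmath}}\alpha=0\quad(j\ne\bar\jmath).
\end{equation}

We next construct an explicit kernel, using the following observation. A real zero-free holomorphic function on $U\cap\C$ has constant sign on $U\cap\R$ if it winds an even number of times about each bounded $\Omega_j$ with $j=\bar\jmath$. To see this, join two real points by a path and close it up with its mirror image.

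For $n\in\mathcal N$, define $\G_n$ by $\log|\G_n|=\frac N2\check Q-\frac12\mathcal H+V_n$, with $\G_n>0$ just to the right of $p$. It is holomorphic, single-valued and zero-free on $U\cap\C$, and it winds $n_j$ times about each bounded $\Omega_j$. Hence it is positive on $U\cap\R$. Put $n^j=n+\mathbf e_j+\mathbf e_{\bar\jmath}-2\mathbf e_0$, where the $\mathbf e_j$ are the unit vectors. The ratio $E_j=\G_{n^j}/\G_n$ does not depend on $n$, and $E_0=1$. Green's formula gives $\frac1{2\pi}\int_U|\nabla V_n|^2=-\sum_j\fl_j(V_n)V_n|_{\Gamma_j}$, and therefore
\begin{equation}\label{rec}
\mathsf p_{n^j}=\mathsf p_n\,e^{2V_n}|E_j|\qquad\text{on }\Gamma_j .
\end{equation}

The map $\iota$ extends to an involution of the Schottky double of $U$. For $\eta\in U$, let $\omega_\eta$ be the differential of the third kind with residues $1,-1$ at $\eta,\iota\eta$ and with zero periods on $\Gamma_1,\dots,\Gamma_\nu$. In terms of the prime form $\mathsf E$ \cite[Chapter II]{Fa}, put
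\[
B(\zeta,\eta)=-\exp\int_p^\zeta\omega_\eta=-\frac{\mathsf E(\zeta,\eta)\,\mathsf E(p,\iota\eta)}{\mathsf E(\zeta,\iota\eta)\,\mathsf E(p,\eta)},\qquad A(\eta)=\pa_\zeta B(\zeta,\eta)\big|_{\zeta=\eta}.
\]
As $\iota p=p$, the function $B$ is meromorphic near $\overline U\times\overline U$. It has a simple zero on $\zeta=\eta$, a simple pole on $\zeta=\iota\eta$, and no other zeros or poles. Define
\begin{equation}\label{model}
\varkappa^*_N(\zeta,\eta)=\sqrt{\frac N{32\pi}}\,\sqrt{A(\zeta)}\sqrt{A(\eta)}\,B(\zeta,\eta)\sum_{n\in\mathcal N}\mathsf p_n\,\G_n(\zeta)\G_n(\eta).
\end{equation}

\begin{lem}\label{modellem}
The kernel $\varkappa^*_N$ is single-valued and antisymmetric. For real $\eta\in U$, the functions
\[
f=\varkappa_N^*(\cdot,\eta),\qquad \tilde f(\zeta)=\frac{\sqrt{A(\zeta)}\sqrt{A(\eta)}}{B(\zeta,\eta)}\sum_n\mathsf p_n\frac{\G_n(\eta)}{\G_n(\zeta)}
\]
form a pair. Moreover, $\sgn(x-\eta)\,r_f(x)$ takes the same positive value at $x=x_j^+$ and $x=x_j^-$.
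\end{lem}

\begin{proof}
Since $\iota^*\omega_\eta=-\omega_\eta$, the product $B(\zeta,\eta)B(\iota\zeta,\eta)$ does not depend on $\zeta$ near $\Gamma_j$. For real $\eta$, the function $B(\cdot,\eta)$ is real. So $\log|B(\cdot,\eta)|$ is constant on each $\Gamma_j$, vanishes on $\Gamma_0$, and has no flux through $\Gamma_1,\dots,\Gamma_\nu$. Green's identity then gives $|B(\cdot,\eta)|^2=E_j(\eta)$ on $\Gamma_j$, and $|B(\zeta,\eta)|=|B(\eta,\zeta)|$ for real $\zeta,\eta$. By analytic continuation from real points near $p$,
\begin{equation}\label{Bid}
B(\zeta,\eta)=-B(\eta,\zeta),\qquad B(\zeta,\eta)B(\iota\zeta,\eta)=E_j(\eta)\quad(\zeta\text{ near }\Gamma_j).
\end{equation}
Near $x_j^\pm$, take a real coordinate with $\iota u=-u$, and write $B=\frac{u-v}{u+v}B_0(u,v)$. Then $B_0(0,0)^2=E_j(x_j^\pm)$. So $A$ has simple poles at $x_j^\pm$, with residues of equal modulus. At $p$ we have $B_0(0,v)=B_0(u,0)=1$, whence
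\begin{equation}\label{Bp}
B=\frac{u-v}{u+v}\big(1+O(uv)\big),\qquad A\,d\zeta=\big(1+O(u^2)\big)\frac{du}{2u}.
\end{equation}

The number $B(\zeta,\bar\zeta)$ is purely imaginary, and it vanishes only for real $\zeta$. By \eqref{Bp}, its imaginary part has the sign of $\im\zeta$ throughout $U$. As $\zeta$ approaches a non-real point of $\Gamma_j$, \eqref{Bid} gives $B(\zeta,\bar\zeta)\sim E_j(\zeta)/\big(A(\zeta)(\zeta-\iota\bar\zeta)\big)$. The vector $\zeta-\iota\bar\zeta$ is asymptotically a positive multiple of $-i\,d\zeta$. Hence
\begin{equation}\label{sign}
A\,d\zeta/E_j\ \text{ is real on $\Gamma_j$ and has the sign of $\im\zeta$.}
\end{equation}
We count windings about a bounded $\Omega_j$ in \eqref{sign}, each boundary pole contributing $-\frac12$. This shows that $A$ has winding number $0$ if $j\ne0$, and $-2$ if $j=0$. For $B/(\zeta-\eta)$ these numbers are $0$ and $-1$. So $\sqrt A$ is single-valued, and $\sqrt{A(\zeta)}\sqrt{A(\eta)}B/(\zeta-\eta)$ is positive at real points.

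On $\Gamma_j$ we have $\G_n(\bar\zeta)\G_n(\zeta)=e^{NQ+2V_n}\sqrt{\Delta Q}/|\im\zeta|$. Using \eqref{rec} and \eqref{Bid}, and shifting the summation index from $n$ to $n^j$, we get
\[
f(\bar\zeta)=\sqrt{\frac{N\Delta Q}{32\pi}}\,\frac{e^{NQ}}{|\im\zeta|}\,\frac{|A|\,E_j}{A\,|E_j|}\,\tilde f(\zeta).
\]
By \eqref{sign} this is the pair relation, and $\tilde f$ is regular at $x_j^\pm$. Finally, at $x=x_j^\pm$ we have $B(x,\eta)^2=E_j(\eta)$ and $|\zeta-x|^{1/2}\G_n(\zeta)\to\mu(x)\Delta Q(x)^{1/4}e^{V_n(x)}$. Thus $|r_f|$ is the same at both points. Its sign was found above.
\end{proof}

\begin{lem}\label{outer}
For $\gamma$ small and real $\zeta,\eta$ with $\zeta-p\asymp\rho$ and $\eta-p\asymp\rho$,
\[
\varkappa_N(\zeta,\eta)=\varkappa_N^*(\zeta,\eta)+O\big(N^{-1/2}\rho^{-C}\mu(\zeta)\mu(\eta)\big).
\]
\end{lem}

\begin{proof}
Put $q=\varkappa_N(\cdot,\eta)$. Below, $N^{-1/4}\le d\le c\rho$ with $c>0$ small, and ``distance'' means distance to $\pa U$.

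\emph{Step 1: the size of $q$.} Let $f\in\mathcal P$ and $0<t<h$. The function $\log|f/\mu|$ is subharmonic in the part $U_t$ of $U$ at distance greater than $t$. Seen from a point $\zeta$ at distance $\gtrsim d$, harmonic measure on $\pa U_t$ has density $O(1/d)$. Its integral of $\log|\im(\cdot)|$ is therefore at least $C\log d$. By Jensen's inequality,
\[
|f/\mu|^2(\zeta)\le d^{-C}\int_{\pa U_t}(\im\zeta')^2|f/\mu|^2\,|d\zeta'| .
\]
On $\pa U_t$ we have $\mu^2\asymp e^{NQ}$. Averaging over $t$ gives $|f(\zeta)|\le N^{1/4}d^{-C}\|f\|_1\mu(\zeta)$. By Lemma~\ref{apriori}(a),
\begin{equation}\label{qb}
|q(\zeta)|\le N^{1/2}d^{-C}\mu(\zeta)\mu(\eta).
\end{equation}

\emph{Step 2: $q$ almost belongs to a pair.} Let
\[
\Psi(z)=\frac1{z-\eta}-\Big\langle\frac1{z-\cdot},q\Big\rangle_s .
\]
Choose a real zero-free $\G$ with $|\G|=\mu e^V$ in $U$. Here $V$ is harmonic, constant on each $\Gamma_j$, and bounded uniformly in $N$; it serves to make the windings integers. The function $\G$ continues across $\pa U$. Let $\chi$ be a cutoff equal to $1$ within $h\log N$ of $U$ and to $0$ beyond $2h\log N$. For $z$ at distance $\asymp d$, on either side of $\pa U$, apply Lemma~\ref{dbar} to $g(\zeta)=\big(\chi\G(\zeta)-\chi\G(z)\big)/(z-\zeta)$. This gives
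\[
\chi\G\Psi(z)=\frac{\G(\eta)}{z-\eta}-\Big\langle\frac{\chi\G}{z-\cdot},q\Big\rangle_s+O(N^{-1}\mu(\eta)).
\]
Up to the same error, the integral may be restricted to collars $|t|=O(h\log N)$, where $t+i\theta$ are conformal coordinates with $\Gamma_j=\{t=0\}$ and $t>0$ in $U$. There the integrand is the product of three factors. The first is $\overline{q/\G}$, which is holomorphic in $t-i\theta$. The second is $1/(z-\zeta)$. The third is an analytic amplitude times $e^{-Nt^2\phi(t,\theta)}$, with $\phi$ analytic and $\phi(0,\theta)=2\Delta Q\,|d\zeta/d\theta|^2$.

Shift $\theta$ by $i(cd-t)$. The first factor then no longer depends on $t$, and it obeys \eqref{qb}. Apply Laplace's method in $t$ and shift back. We obtain
\begin{equation}\label{Cauchy}
\begin{gathered}
\chi\G\Psi(z)=\mathcal C(z)+O(N^{-1}d^{-C}\mu(\eta)),\\
\mathcal C(z):=\frac{\G(\eta)}{z-\eta}+\frac1{2\pi i}\int_{\pa U}\frac{\G\,(q\circ\iota)\,\varpi}{z-\zeta}=O(d^{-C}\mu(\eta)).
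\end{gathered}
\end{equation}
In particular $\mathcal C$ is small outside $U$, where $\chi(z)=0$.

Let $\Psi^\circ=\mathcal C/\G$ in $U$. By the Plemelj formula, $\Psi^\circ d\zeta$ continues across $\pa U$ as $(q\circ\iota)\varpi+\mathcal C\,d\zeta/\G$. Let $(q^\circ,\Psi^\circ)$ be the resulting pair. Near each $\Gamma_j$, the form $\G\,(\G\circ\iota)\,\varpi$ is a fixed form times a constant of order $N^{-1/2}$. So at points of $U$ at distance $\asymp d$, \eqref{Cauchy} gives
\begin{equation}\label{close}
\Psi^\circ-\Psi=O\big(N^{-1}d^{-C}\mu(\eta)/\mu\big),\qquad q^\circ-q=O\big(N^{-1/2}d^{-C}\mu(\eta)\mu\big).
\end{equation}
By the maximum principle, $\G\Psi^\circ=O(\rho^{-C}\mu(\eta))$ up to distance $c\rho$.

\emph{Step 3: the two real points of a curve.} Let $j=\bar\jmath$, and let $\Omega$ be the bounded domain enclosed by $\Gamma'_j$. By Fubini's theorem and $q(\eta)=0$,
\[
\frac1{2\pi i}\oint_{\Gamma'_j}q\Psi\,dz=\pm\langle\mathbf 1_\Omega\,q,q\rangle_s=0,
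\]
because the last integrand is odd in $\im\zeta$. Put $\mathsf r(x)=\sgn(x-\eta)\,r_{q^\circ}(x)/(\sqrt N\mu(\eta))$. Then \eqref{period} and \eqref{close} yield
\begin{equation}\label{squares}
\mathsf r(x_j^+)^2-\mathsf r(x_j^-)^2=O(N^{-1}\rho^{-C}).
\end{equation}
Let $\zeta\in U$ be real with $|\zeta-x|=d$, where $x=x_j^\pm$. Apply Cauchy's estimate to $(\zeta-x)q^\circ/\G$, and use \eqref{close} and Lemma~\ref{apriori}(c). This gives
\begin{equation}\label{rpos}
\mathsf r(x)=\frac{d\,|q(\zeta)|}{\sqrt N\,\Delta Q(x)^{1/4}\mu(\zeta)\mu(\eta)}+O\big(d\rho^{-C}+N^{-1}d^{-C}\big).
\end{equation}
Take $d=N^{-c_1}$ with $c_1$ small and independent of $\gamma$. Then $\mathsf r\ge-N^{-c_1}\rho^{-C}$, so \eqref{squares} implies
\[
\epsilon:=\max_j|\mathsf r(x_j^+)-\mathsf r(x_j^-)|=O(N^{-c_1}\rho^{-C}).
\]

\emph{Step 4: comparison.} Let $\zeta\in U$ be real and at distance $\asymp d$. Let $(f,\tilde f)$ be the pair of Lemma~\ref{modellem} with $f=\varkappa_N^*(\cdot,\zeta)$. The form $(\Psi^\circ f+q\tilde f)\,dz$ is regular at $\infty$ if $\infty\in U$, and its residues in $U$ add up to $q(\zeta)-\varkappa^*_N(\zeta,\eta)$. Integrate it over curves $\Gamma'_j$ at distance $cd$, replace $q$ by $q^\circ$, and use \eqref{period}. The sign of $(x-\zeta)(x-\eta)$ is the same at $x_j^+$ and $x_j^-$. Hence Lemma~\ref{modellem} gives
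\begin{equation}\label{compare}
q(\zeta)-\varkappa_N^*(\zeta,\eta)=O\big(\sqrt N\,d^{-C}(\epsilon+N^{-1})\mu(\zeta)\mu(\eta)\big).
\end{equation}

Now insert \eqref{compare} in \eqref{rpos} with $d=N^{-c_2}$, where $\gamma\ll c_2\ll c_1$. It follows that $\mathsf r(x)$ differs by $o(1)$ from its analogue for $\varkappa_N^*$. The latter is bounded below by a positive constant, since the terms of the sum in \eqref{model} are positive at real points. So \eqref{squares} improves to $\epsilon=O(N^{-1}\rho^{-C})$. Then \eqref{compare} with $d\asymp\rho$ proves the lemma.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{theta}]
Here $\psi$ and $G$ are holomorphic. Let $z,w\in[2L,4L]$, $u=hz$ and $v=hw$. By Lemma~\ref{outer} and \eqref{Bp},
\[
zw\,k_N(z,w)=\frac1{8\sqrt\pi}\,\frac{u-v}{u+v}\,\Xi_N(u,v)+O(N^{-1}\rho^{-C}).
\]
The functions $\Xi_N$ are holomorphic and uniformly bounded in a fixed bidisc. For $u,v>0$, and up to a factor $1+O(u^2+v^2)$, $\Xi_N$ equals $\sum\mathsf p_n\phi_n(u)\phi_n(v)$, where
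\[
\phi_n(u)=(2\delta)^{-1/4}\psi'(u)\sqrt u\;e^{(V_n-\mathcal H/2)(\psi(u))}.
\]
Thus $\Xi_N=1+\beta_N(u+v)+\cdots$ with
\[
\beta_N=\tfrac34\mathsf k-\tfrac12\mathsf b+\sum_n\mathsf p_n\,\pa_xV_n(p).
\]
Restrict \eqref{FN} to the ray $v=\frac32u$. On an interval of length $\asymp\rho$, the polynomial $\sum c_{ab}z^aw^b$ then agrees, up to $O(h\rho^{-C})$, with a function of $u$ that is holomorphic and uniformly bounded in a fixed disc. The linear term of this function is $\frac2{\sqrt\pi}\beta_N(u-v)$. Replace the function by a Taylor polynomial of high degree and compare linear coefficients. This gives $t_N=\beta_N/4+O(h\rho^{-C})$. Since $\gamma$ is arbitrarily small, \eqref{sN} follows from \eqref{st}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
After Subsections~\ref{S31}--\ref{S33}, only the example remains. For $Q_0=|\zeta|^2$, the droplet is $|\zeta|\le\sqrt2=p$, and $\check Q_0=2+2\log(|\zeta|^2/2)$ outside it. Let $Q=(1-\chi)Q_0+\chi\check Q_0$. Here $0\le\chi\le1$ is smooth and radial, is supported in $4\le|\zeta|^2\le6$, and equals $1$ on an annulus. The droplet is unchanged, and
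\[
m_j:=\int|\zeta|^{2j}e^{-NQ}dA=\frac{j!}{N^{j+1}}(1+y_j),\qquad y_j=\frac{N^{j+1}}{j!}\int_4^6r^j\big(e^{-NQ(\sqrt r)}-e^{-Nr}\big)dr .
\]
We have $4N/j\le y_j/y_{j-1}\le6N/j$, and $y_{2N-1}\asymp\sqrt N$ by Stirling's formula.

Up to antisymmetry, the only non-zero skew products of monomials are $\langle\zeta^{j-1},\zeta^j\rangle_s=2m_j$. Inverting this tridiagonal matrix gives
\[
\wt\kappa_N=\sum_{0\le l\le k<N}\vartheta_{kl}\big[a_k(z)b_l(w)-(z\leftrightarrow w)\big],\qquad \vartheta_{kl}=\frac{\prod_{i=l+1}^k(1+y_{2i})}{\prod_{i=l}^k(1+y_{2i+1})}\in(0,1].
\]
Here, with $\lambda=(\sqrt N+z)^2$,
\[
a_k(z)=\sqrt\pi\,e^{z^2-\lambda}\frac{\lambda^{k+1/2}}{\Gamma(k+3/2)},\qquad b_l(z)=e^{z^2-\lambda}\frac{\lambda^l}{l!}.
\]
The kernel $\wt\kappa_N^0$ of $Q_0$ is given by the same sum with $\vartheta_{kl}=1$.

Fix real $z,w$ with $\kappa_{\rm shift}(z,w)\ne0$, and let $k_*=N-\lceil3\log N\rceil$. We have $\vartheta_{kl}=1+O(N^{-3})$ for $k\le k_*$, and $\vartheta_{kl}=\vartheta_{k0}+O(N^{-3})$ for $l\le k_*$. All $a_k,b_l$ are $O(N^{-1/2})$. For $k>k_*$ we have $a_k(z)\sim e^{-z^2}/\sqrt{2N}$. By the central limit theorem, $\sum_{l\le k_*}b_l(w)\to\frac12e^{w^2}\erfc(\sqrt2w)$. Therefore
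\[
\wt\kappa_N^0-\wt\kappa_N=\frac{\kappa_{\rm shift}+o(1)}{2\sqrt N}\sum_{k_*<k<N}(1-\vartheta_{k0})+O(N^{-1}\log^2N).
\]
Whenever $y_{2k}\ge1$ we have $\vartheta_{k0}\le\frac23$, and this happens for at least $c\log N$ values of $k$. So the sum is $\asymp\log N$. The two potentials have the same local data at $p$, and the shift of $Q_0$ is bounded by Theorem~\ref{theta}. Hence $-s_N\asymp\log N$.
\end{proof}

\appendix
\section{Some preliminary estimates}\label{App}

\subsection{Proof of Lemma~\ref{gauss}}
(a) On $\pa\mathcal B$ we have
\[
\tfrac94x^2+\re(z+\bar\xi)^2-4x^2\le-\tfrac34|\xi|^2+2|z||\xi|+|z|^2\le-\tfrac12X^2 .
\]
Derivatives of $f$ cost only powers of $X$. So we may integrate by parts $b$ times, which replaces $P_{a,b}f$ by $F=\pa^b(\xi^af)$. For $\phi=e^{(z+\bar\xi)^2-(\xi+\bar\xi)^2}$ we have $2F\phi=\bar\pa(F\phi)/(z-\xi)$, and $\phi=1$ at $\xi=z$. The Cauchy--Pompeiu formula gives the claim.

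(b) Write $\E(z+\bar\xi)=2e^{(z+\bar\xi)^2}-\E(\xi-2x-z)$. The first term is covered by (a) and Cauchy's estimate. For the second, fix $x$. Apart from a factor depending only on $x$, the integrand is $\xi^af(\xi)\E^{(d)}(s)$ with $s=\xi-2x-z$, which is holomorphic in $\xi$. Move the vertical segment to the other three sides of the rectangle $[x,4X]\times[-X,X]$. There $|s|\ge X/2$ and $|f|\le e^{9x^2/4}$, so the first term of \eqref{Ebound} contributes $O(X^{a-d})$ in total. If $\re s<0$, we are on a horizontal side and $\re s^2\le(|x|+|z|)^2-(X-|z|)^2$. So the second term of \eqref{Ebound} contributes $O(e^{-X^2/2})$. \qed

\subsection{Proof of Lemma~\ref{meso}}
We use the untruncated $\psi$ and $G$, which changes $k_N$ at the points in question by $O(N^{C-\gamma M})$. For a function $f$ write $F=(\psi')^{3/2}e^{-NG}f\circ\psi$. Fix a small $r>0$ and put
\[
\Lambda=C_0\log N,\qquad Y=\frac1\Lambda,\qquad t_0=h\log N,\qquad \Phi(u)=\frac{1+3\Lambda u}{(1+\Lambda u)^2}\,e^{-\Lambda(u-u^2)} .
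\]
On $\mathcal R=[-2t_0,2r]\times[-2r,2r]$ we have $\Phi=1+O(\Lambda^2|u|^2)$ and $|\Phi|\le C/(1+\Lambda|u|)$. Where $t\ge r$ or $|\theta|\ge r$, we have $|\Phi|\le N^{-C_0r^2/2}$. The sign $\approx$ will denote equality up to an arbitrarily high power of $1/N$, times $\|f\|_1$ where $f$ occurs, provided $C_0$ is large.

Let $|v-3\rho|\le2\rho$ and $f\in\mathcal P$. For $|t|\le t_0$, apply the Cauchy--Pompeiu formula to $(u-t)F\Phi$ on $[t,r]\times[-r,r]$. On this rectangle $|F|\le N^Ce^{5t^2/2h^2}\|f\|_1$, and $\bar\pa F$ is smaller than this bound by any power of $N$. Multiply by $e^{-4t^2/h^2}$ and integrate in $t$. The result is
\[
\mathsf E_v(f):=\pi^{3/2}hv\,\Phi(v)F(v)\approx\iint i\theta F(u)\frac{\Phi(u)}{v-u}e^{-4t^2/h^2}\,dt\,d\theta,
\]
where all double integrals run over $|t|\le t_0$, $|\theta|\le r$.

Let $\chi$ be supported in $\mathcal R$ and equal to $1$ on $\frac12\mathcal R$. Let $g_v\in\mathcal P$ be the polynomial that Lemma~\ref{dbar} assigns to the function with transform $-\frac\pi4\chi\Phi/(u+v)$. Put $\lambda_v=\mathsf E_v-\langle g_v,\cdot\rangle_s$. By \eqref{local},
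\[
\lambda_v(f)\approx\iint i\theta F\,b_v\,dt\,d\theta,\qquad b_v=\frac{\Phi(u)}{v-u}e^{-4t^2/h^2}-\frac{\Phi(\bar u)}{v+\bar u}Je^{-NW}.
\]
By \eqref{W}, $Je^{-NW}=e^{-4t^2/h^2}+O\big((|t|+\theta^2)e^{-3t^2/h^2}\big)$. Hence
\[
b_v=e^{-3t^2/h^2}\Big[\frac{b}{v-i\theta}+O(t_0\rho^{-2})\Big],\qquad |b|\le C\min\Big(\Lambda^2\theta^2,\frac1{\Lambda|\theta|}\Big),
\]
with $b$ independent of $v$. We also have $|v\pm i\theta|\asymp\rho+|\theta|$, $\sqrt\Lambda\,t_0\rho^{-2}\le\rho$, and
\[
\|f\|_Y^2\ge c\iint\frac{Y\theta^2}{Y^2+\theta^2}|F|^2e^{-5t^2/h^2}dt\,d\theta .
\]
Let $v'$ be a second point of the same disc. The Cauchy--Schwarz inequality and the substitution $\theta=Ys$ give
\[
\|\lambda_v\|_Y^*=O(\sqrt h),\qquad\|\lambda_v-\lambda_{v'}\|_Y^*=O(\sqrt h\,\rho\Lambda).
\]
By antisymmetry and Lemma~\ref{apriori}(a),
\[
(\lambda_v\otimes\lambda_{v'})\varkappa_N=\big(\lambda_v\otimes(\lambda_{v'}-\lambda_v)\big)\varkappa_N=O(h\rho\Lambda).
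\]
Moreover, $\frac1{(v'+i\theta)(v-i\theta)}-(v\leftrightarrow v')=O(\rho|\theta|^{-3})$, and so
\[
\lambda_v(g_{v'})-\lambda_{v'}(g_v)=O\Big(\rho\iint|b|\,\theta^{-2}e^{-3t^2/h^2}dt\,d\theta+h\rho\Big)=O(h\rho\Lambda).
\]
The reproducing property, used in both variables, gives
\[
(\mathsf E_v\otimes\mathsf E_{v'})\varkappa_N=\mathsf E_{v'}(g_v)-\lambda_v(g_{v'})+(\lambda_v\otimes\lambda_{v'})\varkappa_N .
\]
Here $\mathsf E_{v'}(g_v)\approx-\frac14\pi^{5/2}hv'\Phi(v')^2/(v+v')$. For $v=hz$ and $v'=hw$, the left side is $\pi^3h\,\Phi(v)\Phi(v')\,zw\,k_N(z,w)$, which is antisymmetric. Taking the antisymmetric part of the right side proves the lemma. \qed

\end{document}
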